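\documentclass[a4paper, 11pt]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath, amsthm, amssymb, mathtools, mathrsfs}
\usepackage{hyperref}
\hypersetup{colorlinks = true, citecolor = blue}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{exe}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}

\newcommand\trees{\mathscr{T}_w}
\newcommand\rt{\text{\o}}
\newcommand\glue{\mathbin{\triangleleft}}
\newcommand\harm{\mathsf{HARM}}
\newcommand\unif{\mathsf{UNIF}}
\newcommand\vis{\mathsf{VIS}}
\newcommand\GW{\mathbf{GW}}
\newcommand\pp{\mathbf{p}}
\newcommand\Et{\mathbf{E}}
\newcommand\Pt{\mathbf{P}}
\newcommand\Ea{\mathbb{E}}
\newcommand\Pa{\mathbb{P}}
\newcommand\one{\mathbf{1}}
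\newcommand\LL{\mathcal{L}}
\newcommand\dlow{\underline{d}}
\newcommand\dupp{\overline{d}}
\newcommand\eps{\varepsilon}
\newcommand\hausd{\dim_{\mathrm{H}}}
\DeclareMathOperator\dist{dist}
\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}

\title{Dimension Drop for Arbitrary Flow Rules on Weighted Galton-Watson Trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Rousselin proved that the harmonic measure of a transient random walk in a random environment on a Galton-Watson tree has, apart from one trivial case, a smaller dimension than the boundary. Lyons, Pemantle and Peres conjectured that the dimension drops for every flow rule other than the limit uniform measure. We prove that this conjecture is true if and only if the reproduction law has a finite moment of some order greater than one, and in that case we bound the drop from below. We also find the exact dimension above which a positive flow rule must have an absolutely continuous invariant measure. For the harmonic measure, we obtain a bound that is uniform in the environment, and we extend the dimension drop to all reproduction laws with a finite logarithmic moment.
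\end{abstract}

\noindent\emph{AMS 2020 subject classifications:} Primary 60J80, 37A50; secondary 28A78, 60J50, 60K37.

\section*{Introduction}

Let $t$ be an infinite rooted tree. Its boundary $\partial t$ is the set of its rays, two rays being at distance $e^{-n}$ when their last common vertex has height $n$. A probability measure on $\partial t$ may charge every open set and still be carried by a set whose Hausdorff dimension is smaller than that of $\partial t$. This is the \emph{dimension drop phenomenon}.

The boundary of a Galton-Watson tree whose offspring number $N$ has mean $m$ has dimension $\log m$ (\cite{Hawkes, Lyons90}). On such trees, the dimension drop is known for the harmonic measures of the simple random walk (\cite{LPP95}), of $\lambda$-biased random walks (\cite{LPP96}, see also \cite{Lin, Rou18}) and of walks on trees with random lengths (\cite{CLG, Rou18}). Rousselin \cite{Rou17} proved it for transient random walks in random environments, assuming that $m<\infty$.

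All these measures come from \emph{flow rules}: the random ray goes from a vertex to one of its children with probabilities that depend only on the subtree starting from that vertex. Another flow rule is the limit uniform measure $\unif$. For $m<\infty$, its dimension is $\log m$ if $\Et[N\log N]<\infty$ (\cite{Hawkes, LPP95}) and $0$ otherwise (\cite{Aid20}). Lyons, Pemantle and Peres conjectured in \cite[Section~7]{LPP95} that \emph{every flow rule other than $\unif$ has dimension less than $\log m$}. They proved it for flow rules with an absolutely continuous invariant probability measure, and the dimension drop results quoted above rely on the construction of such a measure for the model at hand. To our knowledge, the general case has remained open.

In this work, we determine the reproduction laws for which the conjecture holds. We use the setting of \cite{Rou17}. Let $N$ have law $\pp=(p_k)_{k\geq1}$, with $p_1<1$ and mean $m\in(1,\infty]$, and let $A=(A_1,\dots,A_N)$ be a random vector of positive weights. In the weighted Galton-Watson tree $T$, whose law is denoted $\GW$, each vertex draws an independent copy of $(N,A)$, which gives the number and the weights of its children. Flow rules may depend on the weights. A flow rule is \emph{positive} if it almost surely charges every vertex, and \emph{intrinsic} if it ignores the weights and commutes with isomorphisms of rooted trees.

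Given a flow rule $\Theta$ and the tree $T$, let $\Xi=(\Xi_n)_{n\geq0}$ be a ray of law $\Theta_T$, and let
\[
  \dlow\coloneqq\liminf_{n\to\infty}-\frac1n\log\Theta_T(\Xi_n),
  \qquad
  \dupp\coloneqq\limsup_{n\to\infty}-\frac1n\log\Theta_T(\Xi_n).
\]
If $\dupp\leq s$ almost surely, then $\hausd\Theta_T\leq s$ almost surely. If $\dlow\geq s$ almost surely, then $\hausd\Theta_T\geq s$ almost surely. When both hold, $\Theta_T$ is almost surely \emph{exact-dimensional} of dimension $s$. For $m<\infty$, the decisive parameter is
\[
  \alpha\coloneqq\sup\{q\geq1:\Et[N^q]<\infty\}\in[1,\infty].
\]
When $\alpha>1$, let $W\coloneqq\lim_n Z_n/m^n$, where $Z_n$ is the size of generation $n$, and let
\[
  \delta(\Theta)\coloneqq\Et\Big[W\sum_{i=1}^N\abs{\Theta_T(i)-\unif_T(i)}\Big].
\]
This number vanishes if and only if $\Theta_T=\unif_T$ almost surely.

\begin{thm}[Dimension drop for all flow rules]\label{thm:drop}
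Assume that $m<\infty$.
\begin{enumerate}
\item If $\alpha>1$, there is a constant $c>0$, depending only on $\pp$, such that every flow rule $\Theta$ satisfies almost surely
\[
  \hausd\Theta_T\leq\log m-c\,\delta(\Theta)^2 .
\]
The same bound holds for $\dupp$. The exponent $2$ cannot be lowered.
\item If $\alpha=1$, there are uncountably many positive intrinsic flow rules $\Theta$ such that, almost surely, $\Theta_T\neq\unif_T$ and $\Theta_T$ is exact-dimensional of dimension $\log m$.
\end{enumerate}
\end{thm}

Thus the conjecture holds if and only if $\Et[N^{1+\eps}]<\infty$ for some $\eps>0$. It fails for instance when $p_k$ is proportional to $k^{-2}(\log k)^{-3}$ for $k\geq2$, although $\Et[N\log N]$ is then finite.

Besides the dimension drop, the theorem of \cite{Rou17} gives exact-dimensionality and a formula for the dimension. These also extend to general flow rules, above a sharp threshold. An \emph{invariant density} of $\Theta$ is a probability density $\kappa$ such that $\kappa\cdot\GW$ is invariant for the Markov chain of the subtrees along $\Xi$.

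\begin{thm}[Threshold for invariant measures]\label{thm:threshold}
Assume that $m<\infty$ and let $d_*\coloneqq(\log m)/\alpha$.
\begin{enumerate}
\item Let $\Theta$ be a positive flow rule such that $\dupp>d_*$ with positive probability. Then $\Theta$ has an invariant density $\kappa$ and, almost surely, $\Theta_T$ is exact-dimensional with
\begin{equation}\label{eq:formula}
  \hausd\Theta_T=\Ea\big[-\log(\Theta_T(\Xi_1))\,\kappa(T)\big].
\end{equation}
In particular, if $\alpha=\infty$, every positive flow rule is almost surely exact-dimensional, with a deterministic dimension.
\item If $\alpha<\infty$, there are uncountably many positive intrinsic flow rules that have no invariant density and are almost surely exact-dimensional of dimension $d_*$. There is also a positive flow rule for which $\dlow=0$ and $\dupp=d_*$ almost surely.
\end{enumerate}
\end{thm}

We finally return to the random walk in the environment given by the weights (\cite{LP92, Faraud}). From a vertex, it goes to a child with probability proportional to the weight of this child, and to the parent with probability proportional to $1$. The $\lambda$-biased walk is the case where all weights equal $1/\lambda$. Let $\Lambda\coloneqq[0,m]$ if $N$ is constant and $\Lambda\coloneqq\{m\}$ otherwise, and set, for $m<\infty$,
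\[
  \Delta\coloneqq\min_{\lambda\in\Lambda}\Et\Big[\frac1N\sum_{i=1}^N 1\wedge\abs{A_i^{-1}-\lambda}\Big].
\]

\begin{thm}[Dimension drop for $\harm$]\label{thm:harm}
Let $1<m\leq\infty$ and assume that the walk is almost surely transient. Its harmonic measure $\harm_T$ is almost surely exact-dimensional, with a deterministic dimension in $(0,\infty]$.
\begin{enumerate}
\item If $\Et[\log N]<\infty$, then $\hausd\harm_T<\hausd\partial T$ almost surely, except for $\lambda$-biased walks on regular trees. If $\Et[\log N]=\infty$, there is no dimension drop when all weights equal $2$.
\item If $m<\infty$ and $\alpha>1$, there is a constant $c>0$, depending only on $\pp$, such that almost surely
\[
  \hausd\harm_T\leq\log m-c\,\Delta^2 .
\]
\end{enumerate}
\end{thm}

For $m<\infty$, the first assertion and (i) are Rousselin's theorem, and (ii) is a quantitative form of it. Indeed, the $m$-biased walk is recurrent (\cite{Lyons90}), so $\Delta$ vanishes only in the exceptional case. For the $\lambda$-biased walk on a non-regular tree, (ii) shows that the drop is at least a constant times $(m-\lambda)^2$; Lin \cite{Lin} proved that it tends to $0$ as $\lambda\uparrow m$. We do not know whether (ii) holds when $\alpha=1$.

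We rely on the ergodic theory of flow rules developed in \cite{LPP95}, but the proof of Theorem~\ref{thm:drop}(i) uses no invariant measure. The number $d_*$ plays the role of the entropy at infinity of a countable Markov shift (see \cite{ITV}). It is attained by rays that visit vertices with more and more children. The closest vertex with at least $D$ children is about $\alpha\log D/\log m$ steps away, and leaving it produces an entropy close to $\log D$. Such vertices are also responsible for the behaviour of $\unif$ found in \cite{Aid20}.

Section~\ref{sec:prelim} fixes the notations and recalls some facts on flow rules. In Section~\ref{sec:gap}, we prove Theorem~\ref{thm:drop}(i) by estimating the sums of the square roots of the flow. Section~\ref{sec:invariant} is devoted to Theorem~\ref{thm:threshold}(i). In Section~\ref{sec:construction}, we build the flow rules announced in the second parts of these two theorems. The harmonic measure is treated in Section~\ref{sec:harm}.

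\section{Notations and preliminaries}\label{sec:prelim}

Unless otherwise stated, we assume that $m<\infty$.

\subsection{Weighted trees}

Our notations are those of \cite{Rou17}. Vertices are finite words on the positive integers, $\rt$ is the root, $\abs{x}$ is the height of $x$, and $y\prec x$ means that $y$ is a strict ancestor of $x$. Let $\trees$ be the space of locally finite weighted trees without leaves. For $x$ in $t$, we denote by $\nu_t(x)$ the number of children of $x$, by $t[x]$ the reindexed subtree starting from $x$, and by $t^{\leq x}$ the tree $t$ deprived of the strict descendants of $x$. The weight of $x$ belongs to $t^{\leq x}$ and not to $t[x]$. Replacing $t[x]$ by $t'$ gives the tree $t^{\leq x}\glue t'$.

We identify $(N,A)$ with the data of the first generation of $T$. The \emph{branching property} states that, on the event $\{x\in T\}$ and given $T^{\leq x}$, the tree $T[x]$ has law $\GW$. Likewise, given the first $n$ generations, the trees $T[x]$ with $\abs{x}=n$ are independent with law $\GW$. For a Borel function $g$ on $\trees$, we write $\Et[g]$ for $\Et[g(T)]$ and $\norm{g}_q$ for its norm in $L^q=L^q(\GW)$.

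Call a Borel set $B\subset\trees$ \emph{hereditary} if, almost surely, $T\in B$ implies $T[i]\in B$ for all $i\leq N$. Then $s=\GW(B)$ satisfies $s\leq\Et[s^N]$, so $\GW(B)$ is $0$ or $1$.

\begin{rem}
Weights can encode marks in any standard Borel space. In a supercritical Galton-Watson tree with leaves, conditioned to survive, the vertices with infinitely many descendants form a Galton-Watson tree without leaves. It has the same boundary and the same $m$ and $\alpha$, and the finite bushes can be seen as marks on it. Hence Theorems~\ref{thm:drop} and~\ref{thm:threshold} also cover trees with leaves.
\end{rem}

\subsection{Flow rules}

A \emph{flow rule} is a Borel map that associates to each $t$ in $\trees$ a probability vector $(\Theta_t(i))_{i\leq\nu_t(\rt)}$. As in \cite{LPP95}, zero entries are allowed. The relations $\Theta_t(\rt)=1$ and
\[
  \Theta_t(xy)=\Theta_t(x)\,\Theta_{t[x]}(y)
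\]
extend it to a unit flow on $t$, that is, to a probability measure on $\partial t$. A flow rule that is only defined almost everywhere is extended arbitrarily.

The rule $\vis$ is given by $\vis_t(i)=1/\nu_t(\rt)$. By the Seneta-Heyde theorem (see \cite[Section~5.1]{LPbook}), there are constants $c_n$ with $c_{n+1}/c_n\to m$ such that $Z_n/c_n$ has almost surely a limit $W(T)$ in $(0,\infty)$. When $\alpha>1$ we take $c_n=m^n$. We have
\[
  W(T)=\frac1m\sum_{i=1}^NW(T[i]),
  \qquad\text{and we set}\qquad
  \unif_T(i)\coloneqq\frac{W(T[i])}{mW(T)}.
\]

Given a flow rule $\Theta$, we denote by $\Pa$, or $\Pa^\Theta$, the law of $(T,\Xi)$, and by $\Ea$ the associated expectation.

\begin{lem}\label{lem:count}
For each $n$, let $F_n$ be a subset of generation $n$, depending measurably on $T$, with $\Et[\#F_n]\leq b^n$. If almost surely $\Xi_n\in F_n$ for all large $n$, then $\dupp\leq\log b$ almost surely. In particular, $\dupp\leq\log m$ almost surely.
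\end{lem}
\begin{proof}
We have $\Pa(\Xi_n\in F_n,\ \Theta_T(\Xi_n)\leq e^{-ns})\leq b^ne^{-ns}$, which is summable for $s>\log b$.
\end{proof}

\subsection{Invariant densities}

In this subsection, $m$ may be infinite. The trees $T_n\coloneqq T[\Xi_n]$ form a Markov chain with transition operator $\Pi g(t)=\sum_i\Theta_t(i)g(t[i])$. By the branching property, $\Et[f\,\Pi g]=\Et[g\,\LL f]$ for non-negative $f$ and $g$, where
\[
  \LL f(t)\coloneqq\Et\Big[\sum_{i=1}^Nf(T^{\leq i}\glue t)\,\Theta_{T^{\leq i}\glue t}(i)\Big].
\]
The operator $\LL$ is positive, preserves integrals and satisfies $\LL1\leq m$. The law of $T_n$ is absolutely continuous with respect to $\GW$, with density
\begin{equation}\label{eq:fn}
  f_n(t)\coloneqq\Et\Big[\sum_{x\in T,\,\abs{x}=n}\Theta_{T^{\leq x}\glue t}(x)\Big],
\end{equation}
and $f_n=\LL^n1$ almost everywhere. The averages $\bar f_n\coloneqq\frac1n\sum_{k<n}f_k$ therefore satisfy
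\begin{equation}\label{eq:cesaro}
  \norm{\LL\bar f_n-\bar f_n}_1\leq2/n.
\end{equation}
An invariant density is a function $\kappa\geq0$ with $\Et[\kappa]=1$ and $\LL\kappa=\kappa$ almost everywhere. For instance, $1$ is an invariant density of $\vis$. The next result comes from \cite[Section~5]{LPP95}. We recall its proof because we also need it for $m=\infty$.

\begin{lem}\label{lem:ergodic}
If a positive flow rule $\Theta$ has an invariant density $\kappa$, then $\Theta_T$ is almost surely exact-dimensional and \eqref{eq:formula} holds, with a value in $(0,\infty]$.
\end{lem}
\begin{proof}
Since $\Et[\kappa\,\Pi\one_{\{\kappa=0\}}]=0$, the set $\{\kappa>0\}$ is hereditary, so it has full measure. Thus $\kappa(T)\cdot\Pa$ is equivalent to $\Pa$, and it is preserved by the shift $(t,\xi)\mapsto(t[\xi_1],\xi_1^{-1}\xi)$.

Let $I$ be a shift-invariant event and $h(t)\coloneqq\Theta_t\{\xi:(t,\xi)\in I\}$. Then $h(T_n)=\Pa(I\mid T,\Xi_n)$ tends to $\one_I$ almost surely. As $\Ea[\kappa(T)\abs{h(T_n)-\one_I}]$ does not depend on $n$, we get $h(T)=h(T_1)=\one_I$ almost surely. So $\{h=1\}$ is hereditary and $I$ is trivial. It remains to apply the ergodic theorem to the non-negative function $-\log\Theta_t(\xi_1)$.
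\end{proof}

\section{Dimension Drop Under a Moment Assumption}\label{sec:gap}

In this section $\alpha>1$, and we fix $q\in(1,2]$ with $\Et[N^q]<\infty$. Constants depend only on $\pp$. Let
\[
  Mg(t)\coloneqq\frac1m\sum_ig(t[i]),\qquad\rho\coloneqq m^{1/q-1}<1 .
\]
The operator $M$ is positive and preserves integrals, so it is a contraction of $L^1$. Moreover $MW=W$ and $M^k1=Z_k/m^k$.

\begin{lem}\label{lem:spectral}
We have $\Et[W]=1$ and $\norm{M^k1}_q\leq\norm{W}_q<\infty$. There is a constant $C_0$ such that, for all $g$ in $L^q$ and $k\geq0$,
\[
  \norm{M^kg-\Et[g]\,W}_q\leq C_0\,\rho^k\norm{g}_q .
\]
\end{lem}
\begin{proof}
The inequality of von Bahr and Esseen \cite{vBE} states that independent centered variables satisfy $\Et\abs{\sum_jX_j}^q\leq2\sum_j\Et\abs{X_j}^q$. Applied conditionally on the first $k$ generations, it gives $\norm{M^kg}_q\leq2\rho^k\norm{g}_q$ whenever $\Et[g]=0$. The choice $g=M1-1$ shows that the martingale $M^k1$ converges in $L^q$, which proves the first assertions. The last one follows by considering $g-\Et[g]\,W$.
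\end{proof}

Now fix a flow rule $\Theta$ and define, for $g\geq0$,
\[
  \Phi g(t)\coloneqq\frac1m\Big(\sum_i\sqrt{\Theta_t(i)\,g(t[i])}\Big)^2 .
\]
By induction,
\begin{equation}\label{eq:phin}
  \Phi^n1(t)=m^{-n}\Big(\sum_{\abs{x}=n}\sqrt{\Theta_t(x)}\Big)^2 .
\end{equation}
The map $\Phi$ is positively homogeneous, and $\Phi g\leq Mg$ by the Cauchy-Schwarz inequality. It is also superadditive: to see that $\Phi(g+h)\geq\Phi g+\Phi h$, expand the square and use $\sqrt{(a+b)(a'+b')}\geq\sqrt{aa'}+\sqrt{bb'}$.

\begin{prop}\label{prop:gap}
There are constants $\eta_0\in(0,1]$ and $C$ such that, for every flow rule $\Theta$ and every $\eta\in(0,\eta_0]$,
\[
  \sum_{n\geq0}(1+\eta)^n\,\Et[\Phi^n1]=\infty
  \quad\Longrightarrow\quad
  \delta(\Theta)\leq C\sqrt\eta .
\]
\end{prop}
\begin{proof}
Fix $k\geq1$ with $C_0\rho^k\leq1/4$, and define $\eta_0$ by $(1+\eta_0)^k=2$. Assume that the series diverges. We may then choose a partial sum $u=\sum_{n<n_0}(1+\eta)^n\Phi^n1$ with $\Et[u]\geq1/\eta$. It belongs to $L^q$ because $\Phi^n1\leq M^n1$. By superadditivity, $(1+\eta)\Phi u\geq u-1$. So $v\coloneqq u/\Et[u]$ has integral $1$ and
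\begin{equation}\label{eq:sub}
  v\leq(1+\eta)\Phi v+\eta\leq(1+\eta)Mv+\eta .
\end{equation}

We first bound $v$ in $L^q$. Iterating \eqref{eq:sub} gives
\[
  v\leq(1+\eta)^kM^kv+\eta\sum_{j<k}(1+\eta)^jM^j1 .
\]
Since $\eta\sum_{j<k}(1+\eta)^j\leq1$, Lemma~\ref{lem:spectral} yields $\norm{v}_q\leq2(\norm{W}_q+\frac14\norm{v}_q)+\norm{W}_q$. Hence $\norm{v}_q\leq6\norm{W}_q$.

Next we compare $v$ with $W$. The function $v-Mv$ has integral $0$ and is at most $\eta Mv+\eta$, so $\norm{v-Mv}_1\leq4\eta$. For every $\ell\geq1$, it follows that
\[
  \norm{v-W}_1\leq\norm{v-M^\ell v}_1+\norm{M^\ell v-W}_1\leq4\ell\eta+6C_0\norm{W}_q\,\rho^\ell .
\]
We take $\ell=\lceil\eta^{-1/2}\rceil$. As $\ell\rho^\ell$ is bounded, we obtain $\norm{v-W}_1\leq C_1\sqrt\eta$.

Finally, we use that the inequality $\Phi v\leq Mv$ is almost an equality. Integrating \eqref{eq:sub} gives $\Et[Mv-\Phi v]\leq2\eta$. Let $a_i\coloneqq\Theta_T(i)\,Mv(T)$ and $b_i\coloneqq v(T[i])/m$. Both families have sum $Mv$, and $(\sum_i\sqrt{a_ib_i})^2=Mv\cdot\Phi v$. Therefore
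\[
  \Big(\sum_i\abs{a_i-b_i}\Big)^2
  \leq\sum_i\big(\sqrt{a_i}-\sqrt{b_i}\big)^2\sum_i\big(\sqrt{a_i}+\sqrt{b_i}\big)^2
  =4Mv\,(Mv-\Phi v),
\]
and $\Et\sum_i\abs{a_i-b_i}\leq2\sqrt{2\eta}$ by the Cauchy-Schwarz inequality. Replacing $v$ by $W$ in this last expectation gives exactly $\delta(\Theta)$, and changes it by at most $2\norm{v-W}_1$. So $\delta(\Theta)\leq(2\sqrt2+2C_1)\sqrt\eta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:drop}(i)]
By Lemma~\ref{lem:count}, we may assume that $\delta(\Theta)>0$. Note that $\delta(\Theta)\leq2$. Let $c'\coloneqq\min(\eta_0/4,1/(2C^2))$ and $\eta\coloneqq c'\delta(\Theta)^2$. Then $\eta\leq\eta_0$ and $C\sqrt\eta<\delta(\Theta)$, so the sequence $(1+\eta)^n\Et[\Phi^n1]$ is bounded by Proposition~\ref{prop:gap}. By \eqref{eq:phin},
\[
  \Pa\big(\Theta_T(\Xi_n)\leq e^{-ns}\big)
  \leq e^{-ns/2}\,\Et\Big[\sum_{\abs{x}=n}\sqrt{\Theta_T(x)}\Big]
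  \leq\big(e^{-ns}m^n\,\Et[\Phi^n1]\big)^{1/2}.
\]
This is summable for $s>\log m-\log(1+\eta)$. Hence $\dupp\leq\log m-\eta/2$ almost surely, which is the desired bound with $c=c'/2$. The following example shows that the exponent is optimal.
\end{proof}

\begin{exe}
Let $0<s<1$. When the root has at least two children, modify $\unif$ by moving the mass $s\min(\unif_t(1),\unif_t(2))$ from the second child to the first. For the resulting flow rule $\Theta$, the number $\delta(\Theta)$ is a positive constant times $s$, and $\sum_i\Theta_t(i)^2/\unif_t(i)\leq1+s^2$. By induction, $\sum_{\abs{x}=n}\Theta_T(x)^2/\unif_T(x)\leq e^{ns^2}$.

Let $F_n$ be the set of vertices of height $n$ with $\Theta_T(x)\geq e^{-nd}$, so that $\#F_n\leq e^{nd}$. The inequalities of Cauchy-Schwarz and H\"older give
\[
  \Et\big[W\,\Theta_T(F_n)^2\big]
  \leq e^{ns^2}m^{-n}\,\Et\Big[\sum_{x\in F_n}W(T[x])\Big]
  \leq\norm{W}_q\,e^{ns^2}\,(e^d/m)^{n(1-1/q)} .
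\]
Thus $\sum_n\Theta_T(F_n)$ is almost surely finite for $d<\log m-\frac{q}{q-1}s^2$. Consequently $\dlow\geq\log m-\frac{q}{q-1}s^2$ almost surely.
\end{exe}

\section{Invariant Measures for Flow Rules of Large Dimension}\label{sec:invariant}

We show that, without an invariant density, the chain $(T_n)$ spends most of its time in a set of small $\GW$-measure, and that few paths of $T$ can do so. The first point is a variant of classical results on the existence of finite invariant measures (see \cite[Section~3.4]{Krengel}).

\begin{lem}\label{lem:escape}
Let $\Theta$ be a flow rule without invariant density, and $0<\gamma<1$. There is a Borel set $G$ with $\GW(G)\geq1-\gamma$ such that, almost surely,
\[
  \limsup_{n\to\infty}\frac1n\sum_{k<n}\one_G(T_k)\leq\gamma .
\]
\end{lem}
\begin{proof}
Choose a subsequence along which, for every integer $R\geq1$, the functions $\bar f_n\wedge R$ converge weakly in $L^2$ to some $\varphi_R$. These limits increase with $R$ to a function $\varphi$ with $\Et[\varphi]\leq1$. We have $\LL(\bar f_n\wedge R)\leq(\LL\bar f_n)\wedge mR$. So, by \eqref{eq:cesaro}, for $0\leq g\leq1$,
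\[
  \Et\big[(\bar f_n\wedge R)\,\Pi g\big]\leq\Et\big[(\bar f_n\wedge\lceil mR\rceil)\,g\big]+2/n .
\]
Letting $n$ and then $R$ go to infinity, we get $\LL\varphi\leq\varphi$. Both sides have the same integral, so they are equal. Our assumption forces $\varphi=0$.

In particular, $\Et[\bar f_\ell\wedge1]\leq\gamma^2$ for some $\ell$. Let
\[
  G_0\coloneqq\{\bar f_\ell\leq1\},\qquad
  h\coloneqq\frac1\ell\sum_{k<\ell}\Pi^k\one_{G_0},\qquad
  G\coloneqq G_0\cap\{h\leq\gamma\}.
\]
Since $\GW(G_0^{\mathrm c})+\Et[h]=\Et[\bar f_\ell\wedge1]$, Markov's inequality gives $\GW(G^{\mathrm c})\leq\gamma$.

Starting from a tree in $G$, the chain makes on average at most $\gamma\ell$ visits to $G$ before time $\ell$. By the Markov property at the first visit, this holds from any starting tree. So the number of visits to $G$ during $[j\ell,(j+1)\ell)$ has conditional expectation at most $\gamma\ell$ given $T_0,\dots,T_{j\ell}$. We conclude by the law of large numbers for bounded martingale differences.
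\end{proof}

\begin{lem}\label{lem:rare}
Let $q\geq1$ with $\Et[N^q]<\infty$, and $b>m^{1/q}$. There is $\eps\in(0,1)$ such that, for every Borel function $w:\trees\to[0,1]$ with $\Et[w]\leq2\eps$ and every $n$,
\[
  \Et\Big[\sum_{\abs{x}=n}\prod_{y\prec x}w(T[y])\Big]\leq b^n .
\]
\end{lem}
\begin{proof}
The left-hand side is $\Et[M_w^n1]$, where $M_wg(t)\coloneqq w(t)\sum_ig(t[i])$. It is thus enough to prove that $\norm{M_wg}_q\leq b$ whenever $g\geq0$ and $\norm{g}_q=1$.

Let $R\geq1$ and $h\coloneqq g\one_{\{g>R\}}$. Let $N_R$ be the number of $i\leq N$ with $g(T[i])>R$. By H\"older's inequality,
\[
  \Big(\sum_ih(T[i])\Big)^q\leq N_R^{q-1}\sum_ih(T[i])^q .
\]
Condition on $N$ and on $T[i]$, with $g(T[i])>R$. Since $\GW(g>R)\leq R^{-q}$, the event $\{N_R\geq2\}$ has conditional probability at most $1\wedge NR^{-q}$. Using $N_R\leq N$ on this event, we get
\[
  \Et\Big[\Big(\sum_ih(T[i])\Big)^q\Big]\leq m+\Et\big[N^q(1\wedge NR^{-q})\big]\eqqcolon m_R .
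\]
As $g\leq h+R$, this gives $\norm{M_wg}_q\leq m_R^{1/q}+R\,\Et[w(T)N^q]^{1/q}$. By dominated convergence, we can fix $R$ with $m_R^{1/q}<b$. Since $N^q$ is integrable, $\Et[w(T)N^q]$ tends to $0$ with $\eps$, uniformly in $w$.
\end{proof}

\begin{prop}\label{prop:upper}
If a flow rule has no invariant density, then $\dupp\leq d_*$ almost surely.
\end{prop}
\begin{proof}
Let $q$, $b$ and $\eps$ be as in Lemma~\ref{lem:rare}. For $\gamma\leq\eps$, take $G$ from Lemma~\ref{lem:escape}. Let $w$ be equal to $\eps$ on $G$ and to $1$ elsewhere, so that $\Et[w]\leq2\eps$. Let $F_n$ be the set of vertices of height $n$ that have at most $2\gamma n$ strict ancestors $y$ with $T[y]\in G$. Then $\eps^{2\gamma n}\,\Et[\#F_n]\leq b^n$, and almost surely $\Xi_n\in F_n$ for all large $n$. By Lemma~\ref{lem:count},
\[
  \dupp\leq\log b+2\gamma\log(1/\eps)\quad\text{almost surely.}
\]
We let $\gamma\downarrow0$, then $b\downarrow m^{1/q}$, and finally $q\uparrow\alpha$ (with $q=1$ if $\alpha=1$).
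\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:threshold}(i)]
Combine Proposition~\ref{prop:upper} and Lemma~\ref{lem:ergodic}. If $\alpha=\infty$, the only remaining case is that $\dupp=0$ almost surely, and $\Theta_T$ is then exact-dimensional of dimension $0$.
\end{proof}

\section{Construction of Flow Rules Without Invariant Measure}\label{sec:construction}

In this section $\alpha<\infty$, so $N$ is unbounded. We build rare sets of trees $S_1,S_2,\dots$ in which a ray can stay forever while producing entropy at a rate close to $d_*$. The ray will pass through these sets one after the other, slowly enough for the transitions to be negligible.

\subsection{Trees with many hubs}

Let $D,K\geq1$ and $L\geq0$ be integers. For $B\subset\trees$, let $\Gamma(B)$ be the set of trees $t$ containing a vertex $x$ such that
\[
  \abs{x}\leq L,\qquad\nu_t(x)\geq D,\qquad\#\{i:t[xi]\in B\}\geq K .
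\]
The sets $\Gamma^n(\trees)$ decrease to a Borel set $S=S(D,K,L)$. By local finiteness, $\Gamma(S)=S$. Call $x$ a \emph{hub} of $t$ if $\nu_t(x)\geq D$ and at least $K$ of the trees $t[xi]$ are in $S$. Then $t\in S$ if and only if $t$ has a hub of height at most $L$. The lower bound in the next lemma follows the usual recursion for the existence of regular subtrees (\cite{PD}).

\begin{lem}\label{lem:param}
For every $\eps>0$, there is a sequence of triples $(D,K,L)$ along which
\[
  L\to\infty,\qquad\GW(S)>0,\qquad L^2\,\GW(S)\to0,\qquad\abs[\Big]{\frac{\log K}{L+1}-d_*}\leq\eps .
\]
\end{lem}
\begin{proof}
The definition of $\alpha$ is equivalent to $\alpha=\liminf_{D\to\infty}-\log\Pt(N\geq D)/\log D$. We let $D$ go to infinity along a sequence for which $\pi\coloneqq\Pt(N\geq D)=D^{-\alpha+o(1)}$. Fix $\gamma\in(0,1/3)$ and set
\[
  L\coloneqq\Big\lfloor\frac{(\alpha-\gamma)\log D}{\log m}\Big\rfloor,\qquad
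  K\coloneqq\lceil D^{1-3\gamma}\rceil,\qquad
  s\coloneqq D^{-2\gamma}.
\]
Then $\log K/(L+1)$ tends to $(1-3\gamma)(\log m)/(\alpha-\gamma)$, which is within $\eps/2$ of $d_*$ if $\gamma$ is small. Moreover $\GW(S)\leq\pi\sum_{\ell\leq L}m^\ell=D^{-\gamma+o(1)}$, so $L^2\,\GW(S)\to0$.

Let $z\coloneqq D^{\alpha-3\gamma/2}$. Since $Z_L^{1/L}\to m$ almost surely, $\Pt(Z_L\geq z)$ tends to $1$. For large $D$, the probability that some vertex of height $L$ has at least $D$ children is therefore at least
\[
  \Pt(Z_L\geq z)\,(1-e^{-\pi z})=D^{-3\gamma/2+o(1)}\geq2s .
\]
Also, $Ds/K\to\infty$. So for large $D$, a binomial variable with parameters $D$ and $s$ is at least $K$ with probability at least $1/2$. Considering the children of the leftmost such vertex, we see that $\GW(B)\geq s$ implies $\GW(\Gamma(B))\geq s$. Hence $\GW(S)\geq s$.
\end{proof}

For $t$ in $S$, let $r(t)\in\{0,\dots,L\}$ be the smallest height of a hub, and let $r(t)\coloneqq\infty$ outside $S$. The value $r(t)$ is determined by the finite sequence $(r(t[i]))_i$. Indeed, it is $0$ if this sequence has length at least $D$ and at least $K$ finite terms. Otherwise, it is $1+\min_ir(t[i])$ if this number is at most $L$, and $\infty$ if not.

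For $t$ in $S$, a child $i$ of the root is \emph{admissible} if
\[
  r(t)=0\ \text{ and }\ t[i]\in S,
  \qquad\text{or}\qquad
  r(t)\geq1\ \text{ and }\ r(t[i])=r(t)-1 .
\]
The \emph{thick rule} of $S$ chooses an admissible child uniformly, and the \emph{thin rule} chooses the leftmost admissible child. Outside $S$, both coincide with $\vis$. Under either rule, a chain started in $S$ stays in $S$, and it is at a hub at least once among any $L+1$ consecutive times. Under the thick rule, each step from a hub has probability at most $1/K$.

\subsection{Flow rules of finite type}

A flow rule $\Theta$ has \emph{finite type} if there is a Borel map $\tau$ from $\trees$ to a finite set such that both $\tau(t)$ and the vector $(\Theta_t(i))_i$ are functions of the sequence $(\tau(t[i]))_i$. The thick and thin rules have finite type, with $\tau=r$.

\begin{lem}\label{lem:type}
Let $\Theta$ have finite type.
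\begin{enumerate}
\item There is $C\geq1$ such that $\Pa(T_n\in B)\leq C\,\GW(B)$ for all $n$ and all Borel sets $B$.
\item Assume that $\GW(B\cap\{\tau=a\})>0$. On the event that $\tau(T_n)=a$ for infinitely many $n$, the chain almost surely visits $B$.
\end{enumerate}
\end{lem}
\begin{proof}
For a given $x$, the flow $\Theta_T(x)$ and the values $\tau(T[y])$ for $y\prec x$ are functions of $T^{\leq x}$ and $\tau(T[x])$. So the $\sigma$-algebras $\mathcal G_n\coloneqq\sigma(\Xi_n,T^{\leq\Xi_n},\tau(T_n))$ increase, and together they generate $\sigma(T,\Xi)$. By the branching property,
\[
  \Pa(T_n\in B\mid\mathcal G_n)=\GW(B\mid\tau=a)\quad\text{on }\{\tau(T_n)=a\}.
\]
This gives (i), where $1/C$ is the smallest non-zero value of $\GW(\tau=a)$. For (ii), let $V$ be the event that the chain visits $B$. Then $\Pa(V\mid\mathcal G_n)\geq\GW(B\mid\tau=a)>0$ whenever $\tau(T_n)=a$, while $\Pa(V\mid\mathcal G_n)\to\one_V$ almost surely.
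\end{proof}

\subsection{Concatenation of the rules}

Let $\mathcal O$ be either the empty set or the set of odd integers. Consider triples $(D_j,K_j,L_j)$, $j\geq0$, with associated sets $S_j$ of positive measure and functions $r_j$. Let $R^j$ be the thin rule of $S_j$ if $j\in\mathcal O$, and the thick rule otherwise. We start with $(D_0,K_0,L_0)=(1,1,0)$, so that $S_0=\trees$ and $R^0=\vis$. Define
\[
  J_k(t)\coloneqq\max\{j\leq k:t\in S_j\},
  \qquad
  \Theta^{(k)}_t(i)\coloneqq R^{J_k(t)}_t(i).
\]
The rule $\Theta^{(k)}$ only involves the triples of index at most $k$. It has finite type, with $\tau=(r_0,\dots,r_k)$. Let $C_k$ be its constant in Lemma~\ref{lem:type}(i).

\begin{lem}\label{lem:hit}
For $k\geq1$, the chain associated to $\Theta^{(k-1)}$ almost surely visits $S_k$.
\end{lem}
\begin{proof}
Let $j<k$. With positive probability, the root has at least $\max(D_j,D_k)$ children, of which $K_j$ have their subtree in $S_j$ and $K_k$ have their subtree in $S_k$. So $\GW(S_k\cap\{r_j=0\})>0$. By Lemma~\ref{lem:type}(ii), the chain associated to $R^j$ almost surely visits $S_k$ on the event $\{T\in S_j\}$.

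Under $\Theta^{(k-1)}$, the sequence $J_{k-1}(T_n)$ is non-decreasing, hence eventually constant. On the event that it equals $j$ from time $n$ on, all the steps after time $n$ follow the rule $R^j$. Since the law of $T_n$ is absolutely continuous with respect to $\GW$, the chain almost surely visits $S_k$ on this event.
\end{proof}

By Lemmas~\ref{lem:param} and~\ref{lem:hit}, we can choose the triples one after the other so that, for $k\geq1$,
\begin{gather}
  \abs[\Big]{\frac{\log K_k}{L_k+1}-d_*}\leq\frac1k,
  \qquad
  L_k\geq1+L_{k-1}+\sum_{j<k}\log K_j,\label{eq:c1}\\
  C_{k-1}\,L_k^2\,\GW(S_k)\leq2^{-k},\label{eq:c2}\\
  \Pa^{\Theta^{(k-2)}}\big(T_n\notin S_{k-1}\text{ for all }n\leq L_k\big)\leq2^{-k}\qquad(k\geq2).\label{eq:c3}
\end{gather}
By \eqref{eq:c2}, the \emph{level} $J(t)\coloneqq\sup\{j:t\in S_j\}$ is finite for almost every $t$. We define the flow rule
\[
  \Theta_t(i)\coloneqq R^{J(t)}_t(i),
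\]
with $R^\infty\coloneqq\vis$. It is intrinsic when $\mathcal O$ is empty.

\begin{prop}\label{prop:example}
Under $\Pa^\Theta$, almost surely, $J(T_n)\to\infty$ and $\dupp=d_*$. Moreover, $\dlow=d_*$ if $\mathcal O$ is empty and $\dlow=0$ otherwise.
\end{prop}
\begin{proof}
The sequence $J(T_n)$ is almost surely finite and non-decreasing. Let $\sigma_k\coloneqq\inf\{n:J(T_n)\geq k\}$. The chains associated to $\Theta$ and to $\Theta^{(k-1)}$, stopped at $\sigma_k$, have the same law. By \eqref{eq:c3}, Lemma~\ref{lem:type}(i) and \eqref{eq:c2},
\[
  \Pa(\sigma_k>L_{k+1})\leq2^{-k-1},
  \qquad
  \Pa(\sigma_k<L_k^2,\ T_{\sigma_k}\in S_k)\leq2^{-k}.
\]
If $\sigma_k<L_k^2$, then $\ell\coloneqq J(T_{\sigma_k})\geq k$ satisfies $\sigma_\ell=\sigma_k<L_\ell^2$ and $T_{\sigma_\ell}\in S_\ell$. So $\Pa(\sigma_k<L_k^2)\leq2^{1-k}$. By the Borel-Cantelli lemma, almost surely,
\begin{equation}\label{eq:times}
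  L_k^2\leq\sigma_k\leq L_{k+1}\leq\sqrt{\sigma_{k+1}}\qquad\text{for all large }k.
\end{equation}

In particular $J(T_n)\to\infty$. This excludes an invariant density $\kappa$, because the law of $J(T_n)$ under $\kappa(T)\cdot\Pa$ would not depend on $n$. By Proposition~\ref{prop:upper}, $\dupp\leq d_*$.

Now let $\sigma_k<n\leq\sigma_{k+1}$, and let $n_j$ be the number of times $\ell<n$ with $J(T_\ell)=j$, so that $\sum_{j\leq k}n_j=n$. These times are consecutive. For $j\notin\mathcal O$, at least $\lfloor n_j/(L_j+1)\rfloor$ of the corresponding steps have probability at most $1/K_j$. Hence
\begin{equation}\label{eq:lower}
  -\log\Theta_T(\Xi_n)\geq\sum_{j\leq k,\ j\notin\mathcal O}n_j\,\frac{\log K_j}{L_j+1}-\sum_{j\leq k}\log K_j .
\end{equation}
The last sum is $O(L_k)$ by \eqref{eq:c1}, thus $O(\sqrt n)$ by \eqref{eq:times}. For fixed $j$, the number $n_j$ stays bounded as $n\to\infty$. When $\mathcal O$ is empty, \eqref{eq:c1} and \eqref{eq:lower} therefore give $\dlow\geq d_*$.

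When $\mathcal O$ is the set of odd integers, take $n=\sigma_{k+1}$, so that $n_k\geq n-\sqrt n$ for large $k$. Along even $k$, \eqref{eq:lower} gives $\dupp\geq d_*$. For odd $k$, the steps at level $k$ have probability $1$. Since $\dupp<\infty$, we then have $-\log\Theta_T(\Xi_n)=-\log\Theta_T(\Xi_{\sigma_k})=O(\sqrt n)$. So $\dlow=0$.
\end{proof}

\subsection{Positive perturbations}

The rule $\Theta$ is not positive. We mix it with $\vis$, in so small a proportion that the ray follows $\vis$ only finitely many times. Let $g\coloneqq\sum_{n\geq0}f_n\geq1$, where $f_n$ is defined from $\Theta$ by \eqref{eq:fn}. For $0<a<1$, set
\[
  \Theta^a_t(i)\coloneqq\Big(1-\frac{a}{g(t)}\Big)\Theta_t(i)+\frac{a}{g(t)}\,\vis_t(i).
\]

\begin{lem}\label{lem:positive}
The flow rule $\Theta^a$ is positive, satisfies the conclusions of Proposition~\ref{prop:example}, and has no invariant density.
\end{lem}
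\begin{proof}
Fix integers $j$ and $\ell\geq1$. Call a time $n$ \emph{late} if $J(T_n)\leq j$ and $J(T_{n'})>j$ for all $n'\geq n+\ell$. Let $e(t)$ be the probability that $0$ is late for the $\Theta$-chain started from $t$. There are at most $\ell$ late times, so $\Et[ge]\leq\ell$. For almost every $t$, we have $e(t)>0$ for some $j$ and $\ell$. Thus $g$ is finite almost everywhere, and $\Theta^a$ is positive.

Under $\Pa^\Theta$, the sum $\sum_n1/g(T_n)$ has expectation $1$. So the ratio $\Theta^a_T(\Xi_n)/\Theta_T(\Xi_n)$ is bounded from below by $\prod_{k\geq0}(1-a/g(T_k))>0$. This ratio is also a non-negative supermartingale, so it is almost surely bounded from above. Let $\Omega$ be the set of pairs $(t,\xi)$ such that $J(t[\xi_n])\to\infty$ and the lower and upper limits of $-\frac1n\log\Theta^a_t(\xi_n)$ have the values given in Proposition~\ref{prop:example}. We have shown that $\Pa^\Theta(\Omega)=1$.

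The $\Theta^a$-chain can be generated as follows. From $t$, with probability $a/g(t)$ it makes a $\vis$-step, which we call a \emph{jump}, and otherwise it makes a $\Theta$-step. Let $\mu_k$ be the law of the tree reached by the $k$-th jump, restricted to the event that this jump exists, and let $\mu_0\coloneqq\GW$. We claim that $\mu_k\leq a^k\,\GW$.

Assume this for some $k$. On the event that the $n$ steps following the $k$-th jump are not jumps, the tree they lead to has law at most $a^kf_n\cdot\GW$. Multiply by $a/g$ and sum over $n$: the tree from which the next jump starts has law at most $a^{k+1}\,\GW$. Since $\GW$ is invariant for $\vis$, the claim follows by induction.

Hence there are almost surely finitely many jumps. For each $n$, on the event that there is no jump from time $n$ on, the law of $(T_n,\Xi_n^{-1}\Xi)$ is absolutely continuous with respect to $\Pa^\Theta$. So this pair is almost surely in $\Omega$ on that event, and then so is $(T,\Xi)$. Thus $\Pa^{\Theta^a}(\Omega)=1$. As before, $J(T_n)\to\infty$ excludes an invariant density.
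\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:threshold}(ii) and Theorem~\ref{thm:drop}(ii)]
When $\mathcal O$ is the set of odd integers, $\Theta^{1/2}$ is a positive flow rule with $\dlow=0$ and $\dupp=d_*$.

Now let $\mathcal O$ be empty. By \eqref{eq:fn}, $g(t)$ only depends on the isomorphism class of the unweighted tree $t$, so the rules $\Theta^a$ are intrinsic. By Lemma~\ref{lem:positive}, they are positive, exact-dimensional of dimension $d_*$ and without invariant density. Since $\Theta$ has no invariant density, it differs from $\vis$ with positive probability. So any two of the rules $\Theta^a$ differ with positive probability. This proves Theorem~\ref{thm:threshold}(ii).

The set of trees on which two positive flow rules define the same flow is hereditary, so it has measure $0$ or $1$. Hence $\Theta^a_T\neq\unif_T$ almost surely, except for at most one value of $a$. When $\alpha=1$ we have $d_*=\log m$, which proves Theorem~\ref{thm:drop}(ii).
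\end{proof}

\section{Application to the Harmonic Flow Rule}\label{sec:harm}

As in \cite{Rou17}, we give the root an artificial parent, at which the walk is reflected. Let $\beta(t)$ be the probability that the walk on $t$ started from the root never visits this parent. We assume that the walk is almost surely transient, so that $0<\beta(T)<1$ almost surely. Then $\harm$ is a positive flow rule and, by the Markov property (see \cite[Section~4]{Rou17}),
\begin{equation}\label{eq:harm}
  \harm_T(i)=\frac{A_i\,\beta(T[i])}{\sum_jA_j\,\beta(T[j])},
  \qquad
  \frac{\beta(T)}{1-\beta(T)}=\sum_{j=1}^NA_j\,\beta(T[j]).
\end{equation}

For $m<\infty$, an invariant density is built in \cite{Rou17} from regeneration times. The following argument also works for $m=\infty$. It uses A\"id\'ekon's bound on the mean number of visited vertices in a generation (\cite[Lemma~2.1]{Aid08}). A similar comparison is used in \cite[Section~2.6]{Monch} for the simple random walk.

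\begin{lem}\label{lem:bounded}
For $1<m\leq\infty$, the flow rule $\harm$ has an invariant density $\kappa$ such that $\beta\leq\kappa\leq1/\Et[\beta]$.
\end{lem}
\begin{proof}
Let $\pi_T(x)$ be the probability, given $T$, that the walk visits $x$. It only depends on $T^{\leq x}$, and
\[
  \pi_T(x)\,\beta(T[x])\leq\harm_T(x)\leq\pi_T(x).
\]
With $V_n\coloneqq\Et[\sum_{\abs{x}=n}\pi_T(x)]$, formula \eqref{eq:fn} gives $V_n\beta\leq f_n\leq V_n$ almost everywhere. Integrating, we get $1\leq V_n\leq1/\Et[\beta]$. So $\beta\leq\bar f_n\leq1/\Et[\beta]$. By \eqref{eq:cesaro}, any weak limit point of $(\bar f_n)$ in $L^2$ is an invariant density, and it satisfies the same bounds.
\end{proof}

\begin{lem}\label{lem:distance}
If $m<\infty$ and $\alpha>1$, then $\Delta\leq C\,\delta(\harm)$, where $C$ depends only on $\pp$.
\end{lem}
\begin{proof}
We write $\delta$ for $\delta(\harm)$, and $\lesssim$ for inequalities up to factors depending only on $\pp$. The law of $W$ depends only on $\pp$. Let $Y\coloneqq\beta/W$ and $\omega\coloneqq1\wedge W$. These functions are evaluated at $T$, or at $T[i]$ when they carry the index $i$. On $(0,\infty)$, we use the scale-invariant metric $\dist(x,y)\coloneqq1-e^{-\abs{\log x-\log y}}$. With $\langle s\rangle\coloneqq1\wedge\abs{s}$, one checks that
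\begin{equation}\label{eq:dist}
  \dist(x,1)\leq\abs{x-1},
  \qquad\text{and}\qquad
  \langle x-z\rangle\leq2\dist(x,z)\quad\text{for }z\leq1 .
\end{equation}
By \eqref{eq:harm}, the ratio $Q_i\coloneqq\harm_T(i)/\unif_T(i)$ equals $mA_i(1-\beta)Y_i/Y$. By the definition of $\delta$,
\begin{equation}\label{eq:Q}
  \Et\Big[\sum_iW_i\dist(Q_i,1)\Big]\leq m\delta .
\end{equation}

We first show that $Y$ is close to a constant. Fix $k\geq2$ with $p_k>0$. The event $\{N=k,\ W_2\geq1\}$ has positive probability, and on this event
\[
  \omega_1\dist(Y_1,A_2Y_2/A_1)=\omega_1\dist(Q_1,Q_2)\leq W_1\dist(Q_1,1)+W_2\dist(Q_2,1).
\]
Given $N=k$, the tree $T[1]$ is independent of $(A,T[2])$. So \eqref{eq:Q} provides a deterministic $y>0$ such that
\begin{equation}\label{eq:Y}
  \Et[\omega\dist(Y,y)]\lesssim\delta .
\end{equation}

Let $B_i\coloneqq1/(mA_i)$. By \eqref{eq:dist},
\begin{align*}
  \langle B_i-1+yW\rangle
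  &\leq2\dist(B_i,1-\beta)+2\dist(yW,\beta)\\
  &\leq2\dist(Q_i,1)+2\dist(Y_i,y)+4\dist(Y,y).
\end{align*}
Note that $\frac1N\sum_i\omega_i\leq1\wedge mW\leq m\omega$. Thus \eqref{eq:Q} and \eqref{eq:Y} yield
\begin{equation}\label{eq:B}
  \Et\Big[\frac1N\sum_i\omega_i\,\langle B_i-1+yW\rangle\Big]\lesssim\delta .
\end{equation}
If $N$ is constant, then $W=\omega_i=1$. Since $B_i>0$, replacing $y$ by $1\wedge y$ does not increase the left-hand side. The choice $\lambda=m(1-1\wedge y)$ then gives $\Delta\lesssim\delta$.

If $N$ is not constant, neither is $W$, because $\Et[W\mid N]=N/m$. Choose $0<w_0<w_1<w_2$ such that $\{w_0\leq W\leq w_1\}$ and $\{W\geq w_2\}$ have positive probability. Given $N=k$ and $A$, consider the two events
\[
  \{w_0\leq W_i\leq w_1\text{ for all }i\leq k\}
  \qquad\text{and}\qquad
  \{W_i\geq w_2\text{ for all }i\leq k\}.
\]
Their conditional probabilities are positive constants. On both, $\omega_1\geq1\wedge w_0$. On the first one $W\leq kw_1/m$, and on the second one $W\geq kw_2/m$. Whatever the value of $B_1$, we therefore have $\abs{B_1-1+yW}\geq yk(w_2-w_1)/(2m)$ on one of them. So \eqref{eq:B} gives $1\wedge y\lesssim\delta$.

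Finally, $\langle B_i-1\rangle\leq\langle B_i-1+yW\rangle+\langle yW\rangle$ and $\Et[\langle yW\rangle]\leq1\wedge y$. By the branching property and \eqref{eq:B},
\[
  \Et[\omega]\;\Et\Big[\frac1N\sum_i\langle B_i-1\rangle\Big]
  =\Et\Big[\frac1N\sum_i\omega_i\,\langle B_i-1\rangle\Big]\lesssim\delta .
\]
Since $\langle A_i^{-1}-m\rangle\leq m\langle B_i-1\rangle$, this proves that $\Delta\lesssim\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:harm}]
By Lemmas~\ref{lem:bounded} and~\ref{lem:ergodic}, $\harm_T$ is almost surely exact-dimensional, and
\[
  \hausd\harm_T=\Et\Big[-\kappa(T)\sum_{i=1}^N\harm_T(i)\log\harm_T(i)\Big]\leq\frac{\Et[\log N]}{\Et[\beta]} .
\]

For $m<\infty$, the dimension drop in (i) is the main theorem of \cite{Rou17}. For $m=\infty$, the tree $T$ contains Galton-Watson subtrees of arbitrarily large finite mean, so $\hausd\partial T=\infty$. The bound above then gives the dimension drop when $\Et[\log N]<\infty$.

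If all weights equal $2$, the walk moves away from the root with probability at least $2/3$ at each step, so $\beta\geq1/2$. Then $\kappa\geq1/2$ and, by \eqref{eq:harm}, $\harm_T(i)\leq2/N$. Hence $\hausd\harm_T\geq\frac12\Et[\log^+(N/2)]$, which is infinite when $\Et[\log N]=\infty$. This completes the proof of (i).

Part (ii) follows from Theorem~\ref{thm:drop}(i) and Lemma~\ref{lem:distance}.
\end{proof}

\end{document}
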